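\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\numberwithin{equation}{section}

\newcommand{\M}{\operatorname{M}}
\newcommand{\de}{\operatorname{d}}
\newcommand{\q}{\operatorname{q}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\ep}{\epsilon}
\newcommand{\jb}[1]{\langle #1\rangle}

\begin{document}

\title[The electrostatic conjecture and odd Aztec windows]{The electrostatic conjecture on the square lattice and the correlation of odd Aztec windows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Ciucu recently found product formulas for the number of domino tilings of Aztec rectangles with odd Aztec windows, when the windows are collinear and have a common height. He deduced Coulomb's law for such windows and, assuming his electrostatic conjecture, a dual of the Aztec diamond theorem. We prove this conjecture on the square lattice, in its strong form: the correlation of holes of arbitrary shapes, charges and positions is asymptotic to the product of their individual correlations and the Coulomb factor, as soon as their mutual distances tend to infinity. We show that a hole has positive correlation exactly when its complement can be tiled, and we evaluate the correlation of every odd Aztec rectangle. This gives an explicit asymptotic product formula for windows of any heights in any positions, and an unconditional dual of the Aztec diamond theorem.
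\end{abstract}

\maketitle

\section{Introduction}

This paper is concerned with the effect that a few holes have on the number of domino tilings of a large region. The question goes back to Fisher and Stephenson \cite{FS}, who measured this effect by the \emph{correlation} $\omega$ of the holes. They predicted that for two monomers of opposite colors it decays like the inverse square root of the distance, and Hartwig \cite{Hart} confirmed this in the direction of a lattice diagonal.

Starting from his results on lozenge tilings \cite{sc,ec}, Ciucu was led to a much more general prediction (see \cite[Conjecture 1]{ov} for lozenges and \cite[Equation (2.12)]{gd} for dominoes). Let the charge $\q(O)$ of a hole $O$ be its excess of white over black unit squares, and let $\de$ be the Euclidean distance. The \emph{electrostatic conjecture} states that for widely separated holes
\begin{equation}
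\omega(O_1,\dotsc,O_r)\sim\prod_{j=1}^r\omega(O_j)\prod_{j<k}\de(O_j,O_k)^{\frac12\q(O_j)\q(O_k)}.
\label{EC}
\end{equation}
Its weak form leaves the multiplicative constant unspecified.

On the square lattice, Ciucu \cite{gd} proved \eqref{EC} for clusters of defects that all lie on one diagonal. Dub\'edat \cite{Dub} settled the Fisher--Stephenson conjecture by establishing Coulomb's law for single monomers in general position. Most recently, Ciucu \cite{C} showed that Aztec rectangles with holes in the shape of odd Aztec rectangles (``odd Aztec windows'') have tiling numbers given by product formulas, provided that the windows have the same height and are lined up along the central diagonal or the one next to it. From this he obtained the weak form of \eqref{EC} for collinear windows of equal height \cite[Remark 3]{C}. He also derived a dual of the Aztec diamond theorem of \cite{EKLP}, under the assumption that \eqref{EC} holds \cite[Theorem 4.6 and Corollary 4.7]{C}.

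We prove \eqref{EC} with no restriction on the shapes, charges or positions of the holes (Theorems \ref{tA} and \ref{tB}), and we compute $\omega(O)$ for all odd Aztec windows (Theorem \ref{tC}). In the bulk, therefore, a product formula holds asymptotically whatever the heights, colors and positions of the windows may be (Corollary \ref{cA}). The dual of the Aztec diamond theorem becomes unconditional, and takes a round form (Corollary \ref{cB}).

Section 2 contains the definitions and Section 3 the statements. Sections 4 and 5 develop the tools, and the theorems are proved in Sections 6--8. We follow Dub\'edat \cite{Dub} in moving one monomer at a time and reading off the change in correlation from a two-valued discrete holomorphic function; a similar scheme is used for the Ising model in \cite{CHI}. What takes us from monomers to arbitrary holes is an estimate (Lemma \ref{lest}) that remains uniform when the monomers are grouped on many different scales.

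\section{The correlation of holes}

Draw the square lattice $L$ in the complex plane with white vertices $\Z[i]$ and black vertices $\Z[i]+\frac{1+i}2$, so that its diagonals are horizontal and vertical. Faces are named by their centers. We set $\de(z,z')=\sqrt2\,|z-z'|$, which gives the edges unit length. Domino tilings are identified with perfect matchings, and $\M(\Gamma)$ is the number of perfect matchings of a graph $\Gamma$.

A \emph{hole} is any finite set $O$ of vertices, connected or not. Its \emph{charge} $\q(O)$ is the number of its white vertices minus the number of its black ones, and $O$ is \emph{neutral} if $\q(O)=0$. Let $T_n=L/n\Z[i]$; this is the toroidal Aztec diamond $T_{n,n}$ of \cite{C}. As in that paper, the correlation of a neutral hole is
\begin{equation}
\omega(O)=\lim_{n\to\infty}\frac{\M(T_n\setminus O)}{\M(T_n)}.
\label{edef}
\end{equation}
Following \cite[Section 2]{gd}, we extend this by induction on $|\q(O)|$, sending auxiliary charges to infinity:
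\begin{equation}
\omega(O)=\frac1c\lim_{v\to\infty}\de(0,v)^{|\q(O)|/2}\,\omega(O\cup\{v\}),
\qquad
c^2=\lim_{b\to\infty}\de(0,b)^{1/2}\,\omega(\{0,b\}).
\label{edef2}
\end{equation}
Here $v$ has the minority color of $O$, $b$ is black, and $c>0$. Thus a single monomer has correlation $\omega(\circ)=c$. The existence of these limits is part of Theorem \ref{tA}. The joint correlation of disjoint holes is the correlation of their union. Note that $\omega$ is invariant under all symmetries of $L$, including those that exchange the colors.

For $k,l\ge0$, the \emph{odd Aztec rectangle} $O_{k,l}$ is the set of vertices in $[0,l]\times[0,k]$. Its charge is $k+l+1$. A translate of it is called white-placed or black-placed according to its majority color.

A \emph{run of $q$ separations} is obtained by taking $q$ consecutive vertices of a diagonal and splitting each into two copies, one keeping the two edges on one side of the diagonal and the other keeping the remaining two. We denote a vertical run by $O_{q,-1}$ and a horizontal one by $O_{-1,q}$. In the proof of Theorem \ref{tC} we use the following case of Ciucu's theorem on the evolution of windows.

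\begin{theo}[{\cite[Theorem 4.2]{C}}]
\label{tev}
Let $k,l\ge0$. Remove from $T_n$ a white-placed $O_{k,l}$ and, far from it, a black-placed $O_{l,k}$. If the resulting graph has a perfect matching, then it has $2^{l-k-1}$ times as many as the graph in which the two windows are replaced by $O_{k+1,l-1}$ and $O_{l-1,k+1}$, with the same centers.
\end{theo}

\section{Arbitrary holes and odd Aztec windows}

Our main result is the following.

\begin{theo}
\label{tA}
The limits \eqref{edef} and \eqref{edef2} exist, and $c>0$. Let $O_1,\dotsc,O_r$ be arbitrary holes, of charges $q_1,\dotsc,q_r$. If $x_1,\dotsc,x_r\in\Z[i]$ and $\min_{j\ne k}|x_j-x_k|\to\infty$, then
\begin{equation}
\frac{\omega(O_1+x_1,\dotsc,O_r+x_r)}{\prod_{j<k}\de(x_j,x_k)^{q_jq_k/2}}\longrightarrow\prod_{j=1}^r\omega(O_j).
\label{eA}
\end{equation}
\end{theo}

The total charge need not vanish, and the distances need not be of comparable size. The next result tells when the limit is zero.

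\begin{theo}
\label{tB}
If $L\setminus O$ has a perfect matching, then $\omega(O)>0$. Otherwise $\omega(O)=0$, and moreover $\omega(O\cup S)=0$ for every hole $S$ sufficiently far from $O$.
\end{theo}

Hence either \eqref{EC} holds with a positive constant, or both of its sides vanish for large separations.

Let $G$ be the Barnes function, so that $G(1)=1$ and $G(z+1)=\Gamma(z)G(z)$.

\begin{theo}
\label{tC}
For $k,l\ge0$ and $q=k+l+1$ we have
\begin{equation}
\omega(O_{k,l})=2^{\frac38q(q-2)-\frac12kl}\,\pi^{-q/2}\,G\left(1+\frac q2\right)^2.
\label{eC}
\end{equation}
\end{theo}

For $q=1$ this reads $\omega(\circ)=2^{-7/24}e^{1/4}A^{-3}$, where $A$ is the Glaisher--Kinkelin constant. This is the value taken in \cite{gd} from Hartwig's theorem. Combining Theorems \ref{tA} and \ref{tC} we obtain the following.

\begin{cor}
\label{cA}
For $1\le j\le r$, let $O_j$ be a white-placed or black-placed window of fixed shape $O_{k_j,l_j}$, with center $z_j$ and charge $q_j=\pm(k_j+l_j+1)$. As the mutual distances tend to infinity,
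\[
\omega(O_1,\dotsc,O_r)\sim\prod_{j=1}^r\frac{2^{\frac38|q_j|(|q_j|-2)}\,G(1+|q_j|/2)^2}{2^{k_jl_j/2}\,\pi^{|q_j|/2}}\prod_{j<j'}\de(z_j,z_{j'})^{q_jq_{j'}/2}.
\]
\end{cor}

Setting $k=l=n$ in \eqref{eC} and using $\Gamma(j+\frac12)=2^{-j}(2j-1)!!\sqrt\pi$ gives the correlation of the odd Aztec diamond.

\begin{cor}[Dual of the Aztec diamond theorem]
\label{cB}
For all $n\ge0$,
\[
\omega(O_{n,n})=2^{-n^2/2}\,\omega(O_{0,2n})=\frac{\bigl(1!!\,3!!\cdots(2n-1)!!\bigr)^2}{2^n}\,\omega(\circ).
\]
\end{cor}

\medskip\noindent
{\it Remark $1$.} The torus can be replaced by any sequence of simply connected regions exhausting $L$ whose inverse Kasteleyn matrices converge entrywise to that of the plane. Indeed, the ratio in \eqref{edef} then converges to the determinant of Lemma \ref{ltor}. This covers the squares used in \cite{FS} and the centered Aztec diamonds used in \cite{gd} (for the convergence in the latter case see \cite{CJY} and \cite{BdT}).

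\medskip\noindent
{\it Remark $2$.} The factor $2^{-kl/2}$ in \eqref{eC}, and its derivation from Theorem \ref{tev} and \eqref{EC}, are due to Ciucu \cite[Theorem 4.6]{C}. He treated the case $k=0$, for the correlation defined through Aztec diamonds, in \cite[Proposition 6.1]{gd}. The expressions for this case displayed in \cite[Remark 8]{C} agree with \eqref{eC} for $q\le2$, but appear to be misprinted beyond that. For $q=4$ they give $24/\pi^2$, while \eqref{eC} gives $8/\pi^2$.

\section{Correlations as determinants}

A \emph{Kasteleyn matrix} of a plane bipartite graph is a weighted adjacency matrix, with black rows and white columns, whose weights have modulus $1$ and have alternating product $(-1)^{k+1}$ around each face of length $2k$. For $L$ we take $K(b,w)=\sqrt2\,(w-b)$ when $b$ and $w$ are adjacent. Write $\xi\cdot(x+iy)=\xi_1x+\xi_2y$. Then $K$ maps the function $e^{i\xi\cdot w}$ to $\mu(\xi)e^{i\xi\cdot b}$, where
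\begin{equation}
\mu=\mu_++\mu_-,\qquad \mu_\pm(\xi)=\sqrt2\,i\,e^{\mp i\xi_2/2}\Bigl(\sin\frac{\xi_1}2\mp\cos\frac{\xi_1}2\Bigr).
\label{emu}
\end{equation}
The term $\mu_+$ comes from the edges in which $b$ is above $w$. Since $|\mu|^2=4(1-\cos\xi_1\cos\xi_2)$, the size of $\mu(\xi)$ is comparable to the distance $\delta(\xi)$ from $\xi$ to $\{(0,0),(\pi,\pi)\}$ modulo $2\pi$. The coupling function
\[
K^{-1}(w,b)=\frac1{4\pi^2}\int_{[-\pi,\pi]^2}\frac{e^{i\xi\cdot(w-b)}}{\mu(\xi)}\,d\xi
\]
is a two-sided inverse of $K$, and its asymptotic expansion \cite[Theorem 4.3]{Ken} gives
\begin{equation}
|K^{-1}(w,b)|\le\frac C{|w-b|},\qquad|K^{-1}(w+1\pm i,b)-K^{-1}(w,b)|\le\frac C{|w-b|^2}.
\label{eK}
\end{equation}

If a matrix differs from the identity in finitely many rows, or in finitely many columns, its determinant means the corresponding principal minor.

\begin{lem}
\label{ltor}
Let $\Gamma$ be a connected plane bipartite graph obtained from $L$ by adding $p$ vertices of each color and altering finitely many edges, and let $\Gamma_n$ be obtained from $T_n$ in the same way. Put $K_0=K\oplus I_p$. If $J$ is a Kasteleyn matrix of $\Gamma$ and $V=J-K_0$ has finitely many nonzero entries, then
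\[
\lim_{n\to\infty}\frac{\M(\Gamma_n)}{\M(T_n)}=|D|,\qquad D=\det(JK_0^{-1})=\det(I+VK_0^{-1}).
\]
\end{lem}

\begin{proof}
Multiplying the column of $x+iy$ by $i^{x+y}$, and the rows by suitable phases, makes $K$ real and translation invariant. So the four Kasteleyn matrices $K^\tau$ of $T_n$, $\tau\in\{\pm1\}^2$, are given by the action of $K$ on functions with $f(z+n)=\tau_1i^nf(z)$ and $f(z+in)=\tau_2i^nf(z)$. Those of $\Gamma_n$ are $J^\tau=(K^\tau\oplus I_p)+V$. By Kasteleyn's theory on the torus \cite{Kas,CR}, the term contributed by a matching to $\det J^\tau$ depends only on the parities of the numbers of its edges that cross the two sides of the fundamental square. Therefore
\[
\M(\Gamma_n)=\frac14\sum_{j,k\in\{0,1\}}\Bigl|\sum_\tau\tau_1^j\tau_2^k\det J^\tau\Bigr|,
\]
and likewise for $T_n$. It suffices to prove that $\det J^\tau=D\det K^\tau+o(\M(T_n))$.

The frequencies $\xi$ allowed by the boundary conditions form a grid of mesh $2\pi/n$. Either this grid stays at distance at least $\pi/2n$ from the zeros of $\mu$, or it contains both zeros. In the first case the entries of $(K^\tau)^{-1}$ are Riemann sums converging to those of $K^{-1}$, and the claim follows from $|\det K^\tau|\le\M(T_n)$.

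In the second case $\det K^\tau=0$. Let $\Delta$ be the product of $|\mu|$ over the grid with the two zeros omitted. Replace the two vanishing multipliers of $K^\tau$ by $t>0$. The new matrix has determinant of modulus $t^2\Delta$. Its inverse is a matrix with bounded entries, plus $t^{-1}n^{-2}$ times a matrix of rank two with bounded entries. Letting $t\to0$ we get $|\det J^\tau|\le Cn^{-4}\Delta$.

To bound $\Delta$, shift the grid by $(\eta/n,0)$, where $\eta>0$ is small and fixed. The product of $|\mu|$ over the shifted grid is the modulus of the determinant of an adjacency matrix of $T_n$ with unimodular weights, so it is at most $\M(T_n)$. The former zeros contribute two factors of order $1/n$. The sum of $\log|\mu|$ over the other points changes by $O(\eta^2n^{-2}\sum\delta(\xi)^{-2})=O(\eta^2\log n)$, because the linear terms cancel under $\xi\mapsto-\xi$. For small $\eta$ this gives $\Delta\le Cn^3\M(T_n)$, which completes the proof.
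\end{proof}

Let $S$ be a hole. For each $s\in S$ choose a face $\phi(s)$ incident with $s$, and draw in it a \emph{pendant} vertex $\hat s$ of the opposite color, joined only to $s$. For counting matchings, this is the same as deleting $S$. Choose signs on the edges of $L$ whose product around a face is $-1$ exactly when the face contains an odd number of pendants. If $|S|$ is even, we use finitely many minus signs. Multiplying the entries of $K$ by these signs and giving the pendant edges weight $1$ produces a Kasteleyn matrix $K_S$. A different choice of signs only multiplies rows and columns by $\pm1$.

Equivalently, we may drop the signs and let $K$ act on \emph{spinors}, that is, on two-valued functions that change sign around each face containing an odd number of pendants. We pass freely between the two descriptions. In estimates, $\hat s$ is considered to be located at $s$.

For neutral $S$, Lemma \ref{ltor} shows that the limit \eqref{edef} exists and equals $|\det(K_SK_0^{-1})|$.

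\begin{lem}
\label{lrat}
Let $S$ be neutral. If $\omega(S)=0$, then $K_Sf=0$ for some nonzero $f=O(1/|z|)$. If $\omega(S)>0$, then $K_S$ has a right inverse $K_S^{-1}$ whose columns are $O(1/|z|)$. In this case, for any neutral $S'$ with $|S'|=|S|$, after identifying the pendants of $S'$ with those of $S$ in a way that respects colors, we have
\begin{equation}
\frac{\omega(S')}{\omega(S)}=\bigl|\det\bigl(I+(K_{S'}-K_S)K_S^{-1}\bigr)\bigr|.
\label{erat}
\end{equation}
\end{lem}

\begin{proof}
The matrix $U=K_SK_0^{-1}$ acts on finitely supported functions. If $\det U=0$, take $h\ne0$ in its kernel and put $f=K_0^{-1}h$. Otherwise put $K_S^{-1}=K_0^{-1}U^{-1}$ and take determinants in $K_{S'}K_0^{-1}=(K_{S'}K_S^{-1})U$. The decay follows from \eqref{eK}.
\end{proof}

\section{The Kasteleyn operator in the presence of monomers}

For a white vertex $x+iy$ let $\ep(x+iy)=(-1)^{x+y}$, and for a function $f$ on white vertices write
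\[
[f]=f-\ep\bar f.
\]
The number $\ep(w)(w-b)/\overline{(w-b)}$ is the same for the four neighbors $w$ of $b$, so $|K(\ep\bar f)|=|Kf|$. Also $\sum_w(w-b)=\sum_w(w-b)^2=0$. Hence, if $F$ is holomorphic in the disc of radius $R\ge2$ about $b$, then
\begin{equation}
|K[F](b)|\le CR^{-2}\sup|F|.
\label{etay}
\end{equation}

We first construct a discrete square root by integrating discrete exponentials, in the manner of \cite{Ken} and \cite{Dub}.

\begin{lem}
\label{lsq}
There is a spinor $P$, branched at the origin, with $P(0)=0$, $KP=0$ at every black vertex, $P(z)=\sqrt{\pi/2}\,z^{1/2}$ for $z=\pm1$, and
\[
P(z)=z^{1/2}-\tfrac14\ep(z)\overline{z^{-1/2}}+O(|z|^{-3/2}).
\]
\end{lem}

\begin{proof}
For a white vertex $z=x+iy=|z|e^{i\theta}$ set
\[
e_\lambda(z)=\Bigl(\frac{1-\lambda}{1+\lambda}\Bigr)^x\Bigl(\frac{1-i\lambda}{1+i\lambda}\Bigr)^y,\qquad
P(z)=\frac1{2\sqrt{2\pi}}\int\bigl(1-e_\lambda(z)\bigr)\lambda^{-3/2}\,d\lambda,
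\]
the integral being taken from $0$ to $\infty$ along $\arg\lambda=-\theta$. Then $P(0)=0$, and $P$ changes sign when $\theta$ increases by $2\pi$. Direct substitution gives $Ke_\lambda=0$ and $K1=0$. The four neighbors of a black vertex lie in one closed quadrant, and their integrands have no poles in the conjugate quadrant. The four rays can thus be rotated to a common one, and $KP=0$ follows.

Let $g(t)$ be the value of $e_\lambda(z)$ at $\lambda=te^{-i\theta}$. Then $g(1/t)=\ep(z)\overline{g(t)}$, and
\[
\log|g(t)|=-x\operatorname{artanh}\frac{2t\cos\theta}{1+t^2}-y\operatorname{artanh}\frac{2t\sin\theta}{1+t^2}\le-\frac{2t|z|}{1+t^2}.
\]
Moreover $\log g(t)=-2t|z|+O(|z|t^3)$ for $t\le\frac12$. So $|g(t)-e^{-2t|z|}|\le C|z|t^3e^{-t|z|}$ for $t\le1$. Splitting the integral at $t=1$ we obtain
\begin{align*}
2\sqrt{2\pi}\,e^{-i\theta/2}P(z)&=\int_0^\infty\frac{1-e^{-2t|z|}}{t^{3/2}}\,dt-\ep(z)\int_0^\infty\frac{e^{-2t|z|}}{t^{1/2}}\,dt+O(|z|^{-3/2})\\
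&=2\sqrt{2\pi|z|}-\ep(z)\sqrt{\frac\pi{2|z|}}+O(|z|^{-3/2}).
\end{align*}
For $z=\pm1$ we have $g(t)=\frac{1-t}{1+t}$, and the left hand side equals $2\pi$.
\end{proof}

Since $P(0)=0$, we may regard both $P(z)$ and $P(z-1)$ as spinors branched at the face $\frac12$. Put $u=z-\frac12$ and $Q(z)=2P(z)-2P(z-1)$. Then
\begin{equation}
KQ=0,\qquad Q=[u^{-1/2}]+O(|u|^{-3/2}),\qquad Q(1)=|Q(0)|=\sqrt{2\pi},
\label{eQ}
\end{equation}
where we take $\arg u=0$ at $z=1$.

\begin{lem}
\label{lliou}
Let $s$ be a single vertex. If $K_{\{s\}}f=0$ and $f=o(|z|^{\q(s)/2})$, then $f=0$.
\end{lem}

\begin{proof}
Suppose $s$ is white. By symmetry we may take $s=0$ and $\phi(s)=\frac12$. The row of $\hat s$ gives $f(0)=0$. Let $\Lambda=(1+i)\Z[i]$. No $v\in\Lambda\setminus\{0\}$ is incident with the branch face, so for such $v$
\[
0=\sum_b\overline{K(b,v)}\,Kf(b)=4f(v)-\sum f(v\pm1\pm i).
\]
In polar coordinates, consider $f^\pm(r,\theta)=f(r,\theta)\pm f(r,\frac\pi2-\theta)$ on $\Lambda$. The spinor $f^-$ vanishes on the closed half-line $\theta=\pi/4$, and $f^+$ vanishes on $\theta=5\pi/4$. Each is single-valued and harmonic off its half-line. By the discrete Beurling estimate \cite{Kes}, simple random walk on $\Lambda$ started at a fixed point has probability $O(R^{-1/2})$ of reaching distance $R$ before hitting the half-line. Since $f=o(|z|^{1/2})$, optional stopping gives $f^\pm=0$. Thus $f=0$ on $\Lambda$.

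The equation at a black vertex now says that $f$ takes equal values at its two neighbors outside $\Lambda$. So $f$ is locally constant on $\Lambda+1$. As it changes sign along the cycle $1,i,-1,-i$, it vanishes there too.

Suppose next that $s$ is black, again with $\phi(s)=\frac12$. Then $Kf=-f(\hat s)\delta_s$. Rotating $Q$ by a right angle about $\frac12$ gives a spinor $\tilde Q=O(|b|^{-1/2})$ on the black vertices, which is annihilated by the transpose of $K$ and has $\tilde Q(s)\ne0$. Summation by parts reduces
\[
-\tilde Q(s)f(\hat s)=\sum_{|b|\le R}\tilde Q(b)\,Kf(b)
\]
to $O(R)$ boundary terms, each of size $o(1/R)$. Hence $f(\hat s)=0$ and $Kf=0$. By the white case, $f-f(0)Q/Q(0)=0$. But $Q$ is not $o(|z|^{-1/2})$, so $f=0$.
\end{proof}

\begin{lem}
\label{lcomp}
Let $r_n\to\infty$, and let $g_n$ be uniformly bounded functions on the white vertices of the discs $|z|<r_n$, with $Kg_n=o(1/r_n)$ uniformly. Then there are holomorphic functions $F,H$ on the unit disc such that, along a subsequence, $g_n(z)=F(z/r_n)+\ep(z)\overline{H(z/r_n)}+o(1)$ locally uniformly in $z/r_n$.
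\end{lem}

\begin{proof}
Let $\chi$ be smooth with compact support in the unit disc, and put $\chi_n=\chi(\cdot/r_n)$. Then $\chi_ng_n=K^{-1}K(\chi_ng_n)$ and $K(\chi_ng_n)=O(1/r_n)$. By \eqref{eK}, the values of $\chi_ng_n$ at two vertices with the same $\ep$, at distance $\eta r_n\le r_n$, differ by $O(\eta\log(2/\eta))$. The Arzel\`a--Ascoli theorem gives the stated expansion with continuous $F$ and $H$. Summing by parts in $\sum_b\chi_n(b)Kg_n(b)=o(r_n)$ yields $\int F\,\bar\partial\chi=0$, so $F$ is holomorphic. The same argument for $\ep\bar g_n$ shows that $H$ is holomorphic.
\end{proof}

Call a set \emph{$d$-separated} if $|s-s'|\ge d$ for any two of its points. Let $\jb z=1+|z|$. For a hole $S$ of any charge, with a distinguished vertex $s_1$, define
\begin{equation}
\rho(z)=\min_{s\in S}\jb{z-s},\qquad
W(z)=\rho(z)^{-a}\jb{z-s_1}^{-a'}\prod_{s\in S}\jb{z-s}^{\q(s)/2},
\label{eW}
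\end{equation}
and $\|f\|=\sup|f|/W$. Here $(a,a')$ is either $(\frac34,-\frac12)$ or $(\frac14,\frac12)$. In both cases $a$ and $a+a'$ belong to $\{\frac14,\frac34\}$. We prove the next lemma by a rescaling argument of a kind that is standard in gluing constructions for elliptic equations (see for instance \cite{PR}).

\begin{lem}
\label{lest}
For each $N$ there are constants $d_0(N)$ and $C$ such that, if $S$ is $d_0(N)$-separated, $1\le|S|\le N$ and $\|f\|<\infty$, then
\[
\|f\|\le C\,\|\rho\,K_Sf\|.
\]
\end{lem}

\begin{proof}
Otherwise there are $n$-separated sets $S_n$ and functions $f_n$ with $\|f_n\|=1$ and $\|\rho_nK_{S_n}f_n\|\to0$. Choose $z_n$ with $|f_n(z_n)|\ge\frac12W_n(z_n)$, and put $r_n=\rho_n(z_n)$ and $g_n=f_n/W_n(z_n)$. We pass to subsequences as needed.

Suppose $r_n$ is bounded. After a translation we may assume that $z_n$, the vertex $s\in S_n$ nearest to it, and the face $\phi(s)$ do not depend on $n$. The other vertices of $S_n$ tend to infinity, so the signs can be chosen to make $K_{S_n}$ agree with $K_{\{s\}}$ on larger and larger discs. Then $g_n$ converges pointwise to some $g\ne0$ with $K_{\{s\}}g=0$ and $g=O(|z|^{\q(s)/2-1/4})$. This contradicts Lemma \ref{lliou}.

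Suppose $r_n\to\infty$, and use the coordinate $\zeta=(z-z_n)/r_n$. Each vertex of $S_n$ either converges or tends to infinity. The set $Y$ of finite limits is nonempty and does not contain $0$. For $y\in Y$, let $q_y$ be the total charge converging to $y$, and put $\Pi(\zeta)=\prod_y(\zeta-y)^{q_y/2}$. Locally uniformly on $\C\setminus Y$,
\[
\frac{W_n}{W_n(z_n)}\longrightarrow W_\infty=\text{const}\cdot|\Pi(\zeta)|\operatorname{dist}(\zeta,Y)^{-a}\,|\zeta-y_1|^{-a'},
\]
where $y_1$ is the limit of the distinguished vertex, and the last factor is absent if that vertex tends to infinity.

Apply Lemma \ref{lcomp} on discs covering $\C\setminus Y$. We obtain holomorphic functions $F$ and $H$ there, possibly two-valued, bounded by $W_\infty$, with $|F(0)|+|H(0)|\ge\frac12$. Around $y$ they are multiplied by $(-1)^{q_y}$, so $F/\Pi$ and $H/\Pi$ are single-valued. These quotients are $O(|\zeta-y|^{-3/4})$ near each $y$, hence entire. They are also $O(|\zeta|^{-1/4})$ at infinity, hence zero. This is again a contradiction.
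\end{proof}

If $S$ is neutral, every function that is $O(1/|z|)$ has finite norm. So by Lemma \ref{lrat}, a neutral $d_0(N)$-separated set of $N$ vertices has positive correlation.

\section{Proof of Theorem \ref{tA}}

We begin with single monomers. The first two lemmas give a version of Dub\'edat's theorem \cite{Dub} in which the error depends only on the smallest distance; the passage to general holes relies on this. Put
\[
E(S)=\prod_{\{s,s'\}\subset S}\de(s,s')^{\q(s)\q(s')/2},\qquad\Phi(S)=\log\frac{\omega(S)}{E(S)}.
\]
In these two lemmas $S$ is neutral, has $N$ vertices and is $d$-separated with $d$ large, and all implied constants depend only on $N$.

\begin{lem}
\label{lstep}
Moving one vertex of $S$ by $\pm1$ or $\pm i$ changes $\Phi(S)$ by $O(d^{-3/2})$.
\end{lem}

\begin{proof}
By symmetry we may assume that $s_1=0$ is moved to $1$, producing the set $S'$. Let $s_2,\dotsc,s_N$ be the other vertices, with charges $q_j$ and faces $\phi_j$, and let $R=\min_{j\ge2}|s_j|\ge d$. Draw $\hat s_1$ in the face $\frac12$ for both $S$ and $S'$. Then $K_S$ and $K_{S'}$ differ only in the row of $\hat s_1$. The function $g=K_S^{-1}(\cdot,\hat s_1)$ has $g(0)=1$, and \eqref{erat} gives
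\[
\omega(S')/\omega(S)=|g(1)|.
\]

We construct an approximation to a multiple of $g$. With $u=z-\frac12$, let
\[
F(z)=u^{-1/2}\prod_{j\ge2}\Bigl(\frac{z-\phi_j}{\frac12-\phi_j}\Bigr)^{q_j/2},\qquad
\alpha=\frac12\sum_{j\ge2}\frac{q_j}{\frac12-\phi_j},\qquad F_0=u^{-1/2}+\alpha u^{1/2}.
\]
Then $\alpha=O(1/R)$, and $F-F_0=O(R^{-2}|u|^{3/2})$ for $|u|\le R/2$. Let $\chi$ be a smooth cutoff, equal to $1$ for $|u|\le R/4$ and to $0$ for $|u|\ge R/3$, with gradient $O(1/R)$. Define
\[
\psi=Q+[\alpha P]-[F_0],\qquad f=[F]+\chi\psi,
\]
and set $f=0$ at the white pendants. Since $KQ=K[\alpha P]=0$, at the black vertices of $L$ we have
\begin{equation}
K_Sf=(1-\chi)K[F]+\chi K[F-F_0]+\bigl(K(\chi\psi)-\chi K\psi\bigr).
\label{eres}
\end{equation}

Use the weight \eqref{eW} with $(a,a')=(\frac34,-\frac12)$, rescaled so that $W(0)=1$. Then $|F|\asymp W\rho^{3/4}\jb z^{-3/2}$ at all vertices, and $W\asymp\jb z^{1/4}$, $\rho\asymp\jb z$ for $|u|\le R/2$. We bound the three terms of \eqref{eres}, using \eqref{etay} where $\rho$ is large and the trivial bound where it is not.

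$(i)$ The first term is $O(|F|\rho^{-2})$ and is supported in $|u|\ge R/4$. Multiplied by $\rho/W$, it is $O(R^{-3/2})$. The same bound holds at a black pendant $\hat s_j$ with $j\ge2$, where $K_Sf=[F](s_j)$.

$(ii)$ The second term is $O(R^{-2}\jb z^{-1/2})$ and is supported in $|u|\le R/3$. Multiplied by $\rho/W$, it is $O(R^{-7/4})$.

$(iii)$ The third term is supported where $|u|\asymp R$. There $\psi=O(R^{-3/2})$, by Lemma \ref{lsq} and \eqref{eQ}, so this term is $O(R^{-5/2})$. Multiplied by $\rho/W$, it is $O(R^{-7/4})$.

The function $K_S(f-f(0)g)$ vanishes at $\hat s_1$ and equals $K_Sf$ elsewhere. By neutrality $F=O(1/|z|)$, so $f-f(0)g$ has finite norm. Lemma \ref{lest} therefore gives $f(1)-f(0)g(1)=O(R^{-3/2})$. On the other hand, by Lemma \ref{lsq} and \eqref{eQ},
\[
f(1)=\sqrt{2\pi}\,(1+\re\alpha)+O(R^{-2}),\qquad|f(0)|=\sqrt{2\pi}+O(R^{-2}).
\]
Thus $\omega(S')/\omega(S)=1+\re\alpha+O(R^{-3/2})$. As $E(S')/E(S)=1+\re\alpha+O(R^{-2})$, the lemma follows.
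\end{proof}

\begin{lem}
\label{lmon}
There is a constant $c_N>0$ such that $\Phi(S)=\log c_N+O(d^{-1/2})$.
\end{lem}

\begin{proof}
Number the vertices by weakly increasing real part, and let $S(t)=\{s_j+jt:1\le j\le N\}$ for integers $t\ge0$. Pass from $S(t)$ to $S(t+1)$ by moving first $s_N$, then $s_{N-1}$, and so on. This takes at most $N^2$ unit moves, through sets that are $\max(d,t)$-separated. Since $\sum_t\max(d,t)^{-3/2}=O(d^{-1/2})$, Lemma \ref{lstep} shows that $\Phi(S(t))$ has a limit, which differs from $\Phi(S)$ by $O(d^{-1/2})$.

It remains to see that another set $S'$ gives the same limit. Pair the vertices of $S(t)$ with those of $S'(t)$, respecting colors. First move the $j$th vertex of $S(t)$ vertically to a height within $1$ of $jt$, for all $j$. Then move each vertex horizontally to the real part of its partner, and finally vertically to its partner. For large $t$ this takes $O_{S,S'}(t)$ moves through $(t/2)$-separated sets, so $\Phi(S(t))-\Phi(S'(t))\to0$.
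\end{proof}

We now compare each hole $O$ with a \emph{model} of it, by which we mean a set $X$ having as many white vertices and as many black vertices as $O$. We may assume that all holes are nonempty. Limits in $x=(x_1,\dotsc,x_r)$ are taken as in Theorem \ref{tA}.

\begin{lem}
\label{lloc}
Let $O_1,\dotsc,O_r$ have total charge zero and $N$ vertices in all, and let $X_j$ be a $d_0(N)$-separated model of $O_j$. Then
\[
\lim_x\frac{\omega(O_1+x_1,\dotsc,O_r+x_r)}{\omega(X_1+x_1,\dotsc,X_r+x_r)}=\prod_{j=1}^r\kappa(O_j,X_j),
\]
where $\kappa(O,X)\in[0,\infty)$ depends only on $O$ and $X$, and $\kappa(X,X)=1$.
\end{lem}

\begin{proof}
For each pair $(O,X)$ fix a matrix $K_X$ and a distinguished vertex of $X$. Identify the pendants of $O$ with those of $X$, and obtain $K_O$ by changing signs along dual paths that lead from the old faces of the pendants to the new ones. Then $K_O-K_X$ has finitely many nonzero entries; if $O=X$ we take it to be zero.

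Let $S=\bigcup_j(X_j+x_j)$ and $S'=\bigcup_j(O_j+x_j)$. Choose the signs so that $K_S$ agrees with the translates of the $K_{X_j}$ on disjoint squares centered at the $x_j$, whose sides tend to infinity. We can then take $K_{S'}-K_S$ to be the sum of the translates of the $K_{O_j}-K_{X_j}$. The determinant \eqref{erat} now has fixed size. It involves only entries $K_S^{-1}(w,b)$ with $b$ at bounded distance from some $x_j$ and $w$ at bounded distance from some $x_k$.

For such a $b$, apply Lemma \ref{lest} with $(a,a')=(\frac14,\frac12)$ and with $s_1$ the distinguished vertex of $X_j+x_j$. It gives
\begin{equation}
|K_S^{-1}(z,b)|\le C\rho(b)\,W(z)/W(b)\quad\text{for all }z.
\label{egr}
\end{equation}
Put $p_k=\prod_{l\ne k}|x_k-x_l|^{q_l/2}$. For $k\ne j$, \eqref{egr} yields
\[
K_S^{-1}(w,b)=O\bigl(p_k\,p_j^{-1}|x_k-x_j|^{-1/2}\bigr).
\]
So after conjugation by the block scalar matrix with entries $p_k$, the off-diagonal blocks in \eqref{erat} tend to zero.

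For the $j$th diagonal block, translate $x_j$ to the origin. The ratio $W(z)/W(b)$ converges pointwise to the same ratio for the set $X_j$ alone. By \eqref{egr}, the functions $K_S^{-1}(\cdot,b)$ are locally bounded, and each of their pointwise limits $g$ has finite norm with respect to $X_j$ and satisfies $K_{X_j}g=\delta_b$. By Lemma \ref{lest} applied to $X_j$, there is at most one such $g$. Hence the block converges to a matrix that depends only on $O_j$ and $X_j$. We define $\kappa(O_j,X_j)$ to be the modulus of its determinant.
\end{proof}

\begin{proof}[Proof of Theorem \ref{tA}]
Suppose first that the total charge is zero. Let $N=\sum|O_j|$, and denote the left hand side of \eqref{eA} by $\Omega(x)$. For every hole $O$ and every $d$ fix a $d$-separated model $O^d$, with $O^d=O$ if $O$ is a single vertex. Clearly
\[
E\Bigl(\bigcup_j(O_j^d+x_j)\Bigr)\sim\prod_jE(O_j^d)\prod_{j<k}\de(x_j,x_k)^{q_jq_k/2}.
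\]
By Lemmas \ref{lmon} and \ref{lloc}, for each large $d$ both $\liminf\Omega$ and $\limsup\Omega$ are of the form
\[
\bigl(1+O(d^{-1/2})\bigr)\,c_N\prod_j\kappa(O_j,O_j^d)\,E(O_j^d).
\]
They are therefore finite. They do not depend on $d$, so letting $d\to\infty$ shows that they are equal, and that the product converges. Applying this to one hole $O$ together with $|\q(O)|$ single vertices, we see that $\nu(O)=\lim_d\kappa(O,O^d)E(O^d)$ exists for every $O$. It equals $1$ for a single vertex, and
\begin{equation}
\lim_x\Omega(x)=c_N\prod_j\nu(O_j).
\label{enu}
\end{equation}

Next we determine $c_N$. Let $e$ range over the four edges at the origin, viewed as holes. A white vertex $y$ far from $S$ has to be matched with one of its neighbors, so $\omega(S)=\sum_e\omega(S\cup(e+y))$. By \eqref{enu}, $c_N=c_{N+2}\sum_e\nu(e)$ for all even $N\ge0$, where $c_0=1$. Hence $c_N=c_2^{N/2}$. By Lemma \ref{lmon}, the second limit in \eqref{edef2} exists and equals $c_2$, so $c_N=c^N$.

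Put $\omega^*(O)=c^{|O|}\nu(O)$. The case $r=1$ of \eqref{enu} shows that $\omega^*=\omega$ on neutral holes. Thus \eqref{eA} holds for $\omega^*$ whenever the total charge is zero.

Now let the total charge be $q\ne0$, and add $|q|$ single vertices of the minority color. Given $\eta>0$, the left hand side of \eqref{eA} for the enlarged system is within $\eta$ of $c^{|q|}\prod\omega^*(O_j)$ once all mutual distances exceed some $R(\eta)$. Fix $x$ with mutual distances exceeding $R(\eta)$, regard $U=\bigcup(O_j+x_j)$ as one hole, and send the added vertices to infinity and away from each other. By the neutral case, the same quantity converges to
\[
c^{|q|}\,\omega^*(U)\Big/\prod_{j<k}\de(x_j,x_k)^{q_jq_k/2}.
\]
This proves \eqref{eA} for $\omega^*$ and every total charge. In particular, taking one hole and one vertex, $\omega^*$ satisfies the recursion \eqref{edef2}. So the limits there exist and $\omega=\omega^*$.
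\end{proof}

\section{Proof of Theorem \ref{tB}}

Suppose $L\setminus O$ has no perfect matching. By Hall's theorem for locally finite graphs, it contains a finite monochromatic set $U$ with fewer than $|U|$ neighbors. This obstruction persists on large tori when further vertices outside $U$ are removed. Hence $\omega(O\cup S)=0$ for all $S$ disjoint from $U$.

Conversely, let $m'$ be a perfect matching of $L\setminus O$. We will graft it onto a typical matching around another hole, using height functions as in \cite{Thu,CKP}. Matchings are identified with their indicator functions on edges.

By Theorem \ref{tA}, a sufficiently separated model $X$ of $O$ has $\omega(X)>0$. Neutralize $X$ by single vertices, take a uniformly random perfect matching of the rest of $T_n$, and let first $n$ and then the added vertices tend to infinity. In the limit we obtain a random perfect matching $m$ of $L\setminus X$, with
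\begin{equation}
\Pr(F\subset m)=\omega(X\cup V(F))/\omega(X)
\label{epr}
\end{equation}
for every finite set $F$ of disjoint edges of $L\setminus X$, where $V(F)$ is its vertex set. A single edge has correlation $\frac14$. So by Theorem \ref{tA},
\begin{equation}
\mathbb E\bigl[(\tfrac14-m(e))(\tfrac14-m(e'))\bigr]\to0
\label{edec}
\end{equation}
as the edges $e$ and $e'$ recede from the origin and from each other.

Direct the dual $e^*$ of each edge $e$ so that the white end of $e$ is on its left. For a function $g$ on faces, let $\nabla g(e)$ be its increment along $e^*$. A function on edges is of the form $\nabla g$ exactly when its sum at each vertex is zero. Let $\tau(e)$ be the sum, over $s\in X$, of $\q(s)/2\pi$ times the signed angle that $e^*$ subtends at $s$. The vertex sums of $\tau$ are given by $\mathbf 1_X$, and $\tau\to0$ at infinity. Since $\q(X)=\q(O)$, there is also a finitely supported integer function $\sigma$ on edges with vertex sums $\mathbf 1_X-\mathbf 1_O$. We may therefore write
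\[
\tfrac14-m-\tau=\nabla h,\qquad m'-m-\sigma=\nabla g',
\]
where $h$ and $g'$ vanish at the face $\frac12$ and $g'$ is integer-valued.

Summing along a dual path and using \eqref{edec} gives $\mathbb E\,h(z)^2=o(|z|^2)$. The increments of $h$ are bounded. So Chebyshev's inequality, applied on a net of mesh $\eta R$ with $\eta$ arbitrarily small, shows that
\begin{equation}
\max_{|z|\le R}|h(z)|=o(R)\quad\text{in probability.}
\label{eflat}
\end{equation}

Let $\mathcal D$ be the set of faces in a disc about the origin, so large that $\sigma(e)=0$ and $|\tau(e)|\le\frac18$ whenever $e^*$ has an end outside $\mathcal D$. There is an integer $B$, independent of $m$, with $|g'|\le B$ on $\mathcal D$. Let $\ell(\mathcal D,z)$ be the least number of edges of $m$ crossed by a directed dual path from $\mathcal D$ to $z$, and define $\ell(z,\mathcal D)$ similarly.

Let $R$ be large and $|z|>R$. A directed path between $\mathcal D$ and $z$, in either direction, has a subpath of at least $R$ edges which lies in the disc of radius $R+1$ and all of whose edges have an end outside $\mathcal D$. On this subpath $m\ge\frac18-\nabla h$. By \eqref{eflat} we can therefore fix $R$ so that, with positive probability,
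\begin{equation}
\ell(\mathcal D,z)\ge B\quad\text{and}\quad\ell(z,\mathcal D)\ge B\qquad\text{for all }|z|>R.
\label{eflex}
\end{equation}

For such an $m$ put
\[
g^+=\max\bigl(0,B-\ell(\mathcal D,\cdot)\bigr),\qquad g^-=\min\bigl(0,\ell(\cdot,\mathcal D)-B\bigr),
\]
\[
g=\max\bigl(g^-,\min(g',g^+)\bigr),\qquad m''=m+\sigma+\nabla g.
\]
We claim that $m''\ge0$. If both ends of $e^*$ are in $\mathcal D$, then $g=g'$ at these ends and $m''(e)=m'(e)$. Otherwise $\sigma(e)=0$, and each of $g^+$, $g^-$ and $g'$ has increment at least $-m(e)$ along $e^*$. This inequality is preserved by maxima and minima, which proves the claim. Since $m''$ is integer-valued with vertex sums $1-\mathbf 1_O$, it is a perfect matching of $L\setminus O$. By \eqref{eflex}, $g(z)=0$ for $|z|>R$.

Let $F$ be the set of edges of $m$ that meet the disc of radius $R+2$. There are finitely many possibilities for $F$, so one of them occurs together with \eqref{eflex} with positive probability. By \eqref{epr}, the hole $H=X\cup V(F)$ then has $\omega(H)>0$. The matching $m''$ contains $m\setminus F$. Hence $O\subset H$, and the remaining edges of $m''$ form a perfect matching of $H\setminus O$. Any matching that leaves out $H$ can thus be completed to one that leaves out $O$, and so $\omega(O)\ge\omega(H)>0$. \hfill$\square$

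\section{Proof of Theorem \ref{tC}}

Fix $q\ge1$, and let $a_k=\omega(O_{k,q-1-k})$ for $0\le k<q$. The matchings of a graph with a run of $q$ separations can be sorted according to the partners of the $2q$ copies. Each class is counted by the matchings with a certain hole, made of the $q$ vertices and their $2q$ partners. Let $a_q$ be the sum of the correlations of these holes over all classes. By linearity, Theorem \ref{tA} applies to the run as if it were a hole of correlation $a_q$, with charge $-q$ if the split vertices are white and $q$ if they are black. We first show that
\begin{equation}
a_0a_q=2^{3q^2/4-q}\,\pi^{-q}\,G(1+q/2)^4.
\label{eprod}
\end{equation}

Let $d\ge1$. Form $\Gamma$ from $L$ by attaching pendants to the white vertices $x=1-q,\dotsc,0$, in the faces $x+\frac12$, and by making separations at $y=d+1,\dotsc,d+q$. For $x\in\Z$, let $Z_x$ be the part of the column of $x$ in $K$ that comes from the two upper edges.

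Multiplying each $Z_x$ by a sign $\zeta_x$ multiplies the alternating product at the face $x+\frac12$ by $\zeta_x\zeta_{x+1}$, and affects no other faces. Take $\zeta_x=(-1)^{x+q-1}$ for $1-q\le x\le0$, take $\zeta_x=\zeta:=(-1)^q$ for $1\le x\le d$, and take $\zeta_x=1$ otherwise. This gives the correct signs at the faces with pendants. The separations merge $q+1$ faces into one of length $4(q+1)$, whose alternating product is $(-1)^{q+1}\zeta=-1$, as required. So we have a Kasteleyn matrix $J$ of $\Gamma$.

Regard the upper copies as the added white vertices. Add the column of each upper copy to that of the lower copy, and use the pendant rows to remove the signs from the columns $x\le0$. These operations preserve the determinant in Lemma \ref{ltor}, and turn $J$ into
\[
\begin{pmatrix}K+(\zeta-1)\sum_{x=1}^dZ_x\delta_x^T&(Z_y)_{d<y\le d+q}\\[3pt](\delta_x^T)_{-q<x\le0}&0\end{pmatrix}.
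\]
By \eqref{emu}, the mean of $\mu_+/\mu$ over $\xi_2$ is $1$ for $-\pi<\xi_1<0$ and $0$ for $0<\xi_1<\pi$. Hence $(K^{-1}Z_y)(x)=s(x-y)$, where
\[
s(0)=\frac12,\qquad s(x)=\frac1{i\pi x}\ \text{ for odd }x,\qquad s(x)=0\ \text{ for even }x\ne0.
\]
Use $\det(JK_0^{-1})=\det(K_0^{-1}J)$ and expand along the pendant rows. Lemma \ref{ltor} then shows that $\lim_n\M(\Gamma_n)/\M(T_n)$ equals
\[
D_d=\bigl|\det(t_{xy})_{1-q\le x\le d,\ 1\le y\le d+q}\bigr|,\qquad
t_{xy}=\begin{cases}\delta_{xy}+(\zeta-1)s(x-y),&y\le d,\\ s(x-y),&y>d.\end{cases}
\]

Put $\beta=q/2$. If $q$ is even, only the block $x\le0$, $y>d$ matters. It splits according to parity into two Cauchy determinants of order $\beta$, in which $x$ and $y$ run over progressions of step $2$. Each has modulus asymptotic to $\pi^{-\beta}2^{\beta(\beta-1)}G(1+\beta)^2d^{-\beta^2}$.

If $q$ is odd, then $t_{xy}=0$ whenever $x-y$ is even. Splitting according to parity gives $D_d=2^{-q}\Delta_{\lfloor(d+q)/2\rfloor}\Delta_{\lceil(d+q)/2\rceil}$, where by Cauchy's formula
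\begin{align*}
\Delta_n=\Bigl|\det\Bigl(\frac1{\pi(k-j+\beta)}\Bigr)_{j,k=1}^n\Bigr|
&=\prod_{j=0}^{n-1}\frac{j!^2}{|\Gamma(j+1+\beta)\Gamma(j+1-\beta)|}\\
&\sim|G(1+\beta)G(1-\beta)|\,n^{-\beta^2}.
\end{align*}
The last step uses $G(n+1)^2\sim n^{-\beta^2}G(n+1+\beta)G(n+1-\beta)$. Induction on $\beta=\frac12,\frac32,\dotsc$, with the reflection formula for $\Gamma$, shows that $|G(1-\beta)|=\pi^{-\beta}G(1+\beta)$.

For both parities we conclude that
\[
D_d\sim2^{q^2/2-q}\,\pi^{-q}\,G(1+q/2)^4\,d^{-q^2/2}.
\]
By Theorem \ref{tA}, $(\sqrt2\,d)^{q^2/2}D_d\to a_0a_q$. This proves \eqref{eprod}, and in particular $a_0>0$.

Suppose that $0\le k<q$ and $a_k>0$, and let $l=q-1-k$. By Theorem \ref{tA}, a large torus with a white-placed $O_{k,l}$ and a distant black-placed $O_{l,k}$ has perfect matchings, so Theorem \ref{tev} applies. Divide its conclusion by $\M(T_n)$, let $n\to\infty$, and then let the distance tend to infinity. Theorem \ref{tA} and the symmetry of $\omega$ give
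\[
a_k^2=2^{q-2-2k}a_{k+1}^2.
\]
By induction, $a_k=2^{-k(q-1-k)/2}a_0$ for $0\le k\le q$. In particular $a_q=2^{q/2}a_0$. Substituting this into \eqref{eprod} yields $a_0=2^{3q(q-2)/8}\pi^{-q/2}G(1+q/2)^2$, and \eqref{eC} follows. \hfill$\square$

\section{Concluding remarks}

We have shown that, to leading order, a hole on the square lattice acts on distant holes only through its charge and its individual correlation. The latter is positive unless the hole obstructs tilings, and for odd Aztec windows it is given by the product \eqref{eC}.

These results concern the bulk limit, and do not give exact counts for finite Aztec rectangles with windows in general position. Our proof provides a rate of convergence for single monomers (Lemma \ref{lmon}), but not for general holes. We have also not treated the lozenge version of the conjecture \cite{ov}. The main ingredients that would have to be replaced on the hexagonal lattice are Lemmas \ref{lsq} and \ref{lliou}, which describe the neighborhood of one monomer.

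\end{document}
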